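\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\Gd}{\check G}
\newcommand{\Md}{\check M}
\newcommand{\Pd}{\check P}
\newcommand{\Td}{\check T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Or}{\mathbf O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
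\newcommand{\bQ}{\mathbf Q}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\ICoh}{IndCoh}

\begin{document}

\title{Singular support, constant terms, and Arthur's decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Gaitsgory, Kazhdan, V.~Lafforgue and Raskin that the filtration of unramified automorphic functions by coherent singular support closes up to Arthur's decomposition of $L^2$. The proof applies to every split semisimple group over a function field, under the characteristic hypotheses of restricted geometric Langlands.

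We also treat arbitrary level and arbitrary characteristic. There we show that the compactly supported part of each step of Arthur's filtration is dense in that step, and is the image of an explicit rational ideal in the Iwahori--Hecke algebra at one place. The discrete spectrum, including the residues of Eisenstein series, is the Hecke-finite part of the associated graded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{} Let $X$ be a smooth, projective, geometrically connected curve over $\mathbb F_q$, with function field $F$, and let $G$ be a split semisimple group. For an effective divisor $D$ with principal congruence subgroup $K_D$, write
\[
\cC\subset L^2
\]
for the compactly supported and the square-integrable complex functions on $G(F)\backslash G(\mathbb A)/K_D$. Fix a closed point $x\notin D$, and let $r$ be the cardinality of its residue field. The spherical Hecke algebra $\cZ=\cO(\Gd/\!/\Gd)$ at $x$ acts on $L^2$ by commuting normal operators.

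Arthur \cite{Ar} predicted that their spectrum is organized by the nilpotent orbits in $\fg=\operatorname{Lie}\Gd$. Given an orbit $\Or$, choose an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ with $e\in\Or$. Let $R_\Or\subset\Gd/\!/\Gd$ consist of the classes of $c\,r^{h/2}$, where $c$ is a compact element centralizing the triple. These sets are compact and pairwise disjoint. Let $L^2_\Or$ be the spectral subspace attached to $R_\Or$. For a closed invariant subset $Y$ of the nilpotent cone, put
\[
L^2_Y=\bigoplus_{\Or\subset Y}L^2_\Or .
\]

\subsubsection{} When $D=0$, the same sets $Y$ index a second filtration, of homological origin. After choosing $\overline{\mathbb Q}_\ell\simeq\mathbb C$, restricted geometric Langlands identifies $\cC$ with the trace of Frobenius on $\ICoh_\Nilp(\LS_{\Gd})$. Bounding the singular support of \cite{AG} gives
\[
\cC^\can_Y=\Tr\big(\mathrm{Frob};\ICoh_Y(\LS_{\Gd})\big).
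\]
Beraldo, Lin and Reeves \cite{BLR} showed how traces of this kind localize over a stack of Arthur parameters, motivated by the expectation that this filtration accounts for Arthur's theory. Gaitsgory, Lafforgue and Raskin, jointly with Kazhdan, made the expectation precise \cite[\S0.3 and \S3]{GLR1}. They conjectured that \emph{the closure of $\cC^\can_Y$ in $L^2$ is $L^2_Y$}.

\subsubsection{} Several parts of this picture have since been established. In \cite{GLR2} it is shown that the $\cC^\can_Y$ are honest subspaces of $\cC$, and their subquotients are computed. The preprint \cite{OAI2} proves that these subspaces are rational. The preprint \cite{OAI1} proves that discrete Satake parameters lie in the sets $R_\Or$, at any level. The two filtrations are compared on \emph{cusp forms} in \cite[Remark 0.4.6]{GLR2} and \cite[Corollary 7.5]{OAI2}.

This leaves the Eisenstein spectrum. A residual form is not compactly supported, and its Satake parameter lies in the Zariski closure of the continuous spectrum. So it cannot be isolated by applying Hecke operators to $\cC$. Finding an algebro-geometric interpretation of these residues is posed as an open problem in \cite[\S0.4.9]{GLR2}.

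\subsection{Statement of results}

\subsubsection{Comparison of the filtrations} Our first result is the conjecture, in a stronger form. Say that \emph{hypothesis (GL)} holds if the characteristic satisfies the assumptions of \cite{GR,OAI3,GLR2} for $G$ and its Levi subgroups. The statements we take from those papers are listed in \S\ref{s:inputs}.

\begin{theorem}\label{thm:can}
Let $D=0$ and assume (GL). For every $Y$ and every isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$,
\[
\cC^\can_Y=\cC\cap L^2_Y,
\]
and this subspace is dense in $L^2_Y$.
\end{theorem}

\subsubsection{Extension to arbitrary level} For general $D$ we replace singular support by two elementary constructions. The first is local. Let $\cH$ be the Iwahori--Hecke algebra at $x$, with spherical idempotent $1_K$. For semisimple $s\in\Gd$, let $L(s)$ be the irreducible spherical $\cH$-module with Satake parameter $s$.

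For a standard parabolic $P=MU$ and semisimple $t\in\Md$, put
\[
V(P,t)=\{A\in\operatorname{Lie}\Pd:\Ad(t)A=rA\}.
\]
This is a vector space of nilpotent elements, so a unique orbit $\Or(P,t)$ meets it in a dense subset. Abbreviate $\Or(s)=\Or(G,s)$, and define a two-sided ideal
\[
\cH_Y=\bigcap_{\Or(s)\not\subset Y}\operatorname{Ann}_\cH L(s).
\]
Let $\cC^\Iw$ be the analogue of $\cC$ with Iwahori level at $x$, and set
\[
\cC_Y=1_K\cdot\cH_Y\cdot\cC^\Iw\ \subset\ \cC .
\]

\subsubsection{}\label{s:exponent} The second construction is global. Let $\cA$ be the space of automorphic forms of level $K_D$, that is, of $\cZ$-finite functions. It pairs bilinearly with $\cC$. The normalized constant term of $f\in\cA$ along $P$ splits into generalized eigenvectors $f_{P,t}$ for the spherical Hecke algebra $\cZ_M$ of $M$ at $x$, where $t\in\Md/\!/\Md$. Call $(P,t)$ an \emph{exponent} of $f$ if $f_{P,t}\ne0$. We allow $P=G$. Define
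\[
\cA^Y=\{f\in\cA:\ \Or(P,t)\not\subset Y\text{ for every exponent $(P,t)$ of $f$}\}.
\]

\begin{theorem}\label{thm:level}
Let the level $D$ and the characteristic be arbitrary. Then:
\begin{itemize}
\item[(a)] $\cC_Y=\cC\cap L^2_Y$;
\item[(b)] $\cC_Y$ is dense in $L^2_Y$;
\item[(c)] the annihilator of $\cC_Y$ in $\cA$ is $\cA^Y$;
\item[(d)] $\cC_Y$ is defined over $\mathbb Q$ and does not depend on $x$.
\end{itemize}
\end{theorem}

\subsubsection{Application to the residual spectrum} Put $\partial\Or=\overline\Or\smallsetminus\Or$ and $\gr_\Or\cC=\cC_{\overline\Or}/\cC_{\partial\Or}$. By Theorem \ref{thm:level}, orthogonal projection embeds $\gr_\Or\cC$ densely in $L^2_\Or$.

\begin{theorem}\label{thm:disc}
For arbitrary level and characteristic, this embedding restricts to an isomorphism
\[
(\gr_\Or\cC)^{\cZ\text{-finite}}\ \xrightarrow{\ \sim\ }\ L^2_{\mathrm{disc}}\cap L^2_\Or .
\]
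\end{theorem}

In the setting of Theorem \ref{thm:can}, the left side is the algebraic discrete series that \cite{GLR2} computes in terms of elliptic Arthur parameters. So that computation describes the whole discrete spectrum, residues included.

\subsubsection{What is assumed, and what is not proved} Theorems \ref{thm:level} and \ref{thm:disc} use one result of the preprint \cite{OAI1}, stated below as Theorem \ref{thm:A}. For $D=0$ and under (GL) we prove that result independently, so Theorem \ref{thm:can} relies on neither \cite{OAI1} nor \cite{OAI2}. At ramified level we do not prove that discrete forms have elliptic Arthur parameters, and we do not compute multiplicities.

\subsection{Examples}

\subsubsection{The case of $\mathrm{SL}_2$}\label{s:sl2} Let $\alpha$ be the positive root of $\Gd$. The constant function has the exponent $(B,t)$ with $\alpha(t)=r$, and $\Or(B,t)$ is the regular orbit. The pair $(B,t^{-1})$ gives the same Satake parameter, but $\Or(B,t^{-1})=0$. Thus the condition defining $\cA^Y$ is finer than any condition on Hecke eigenvalues.

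Here $\cH_{\{0\}}$ is the annihilator of the trivial representation. The space $\cC_{\{0\}}$ consists of the functions of integral zero, and the quotient $\cC/\cC_{\{0\}}$ projects onto the constants.

\subsubsection{The tempered step} It is proved in \cite{GLR1} that $\cC^\can_{\{0\}}$ is generated by the vacuum Poincar\'e function under excursion operators. By Theorem \ref{thm:can}, a compactly supported unramified function is obtained in this way if and only if its spectral measure is supported on compact Satake parameters.

\subsection{Miscellanea}

\subsubsection{} We compare filtrations by showing that each has annihilator $\cA^Y$. For singular support this follows from a Langlands classification of traces, Theorem \ref{thm:class}. The geometric reason for it is that a Weil local system with an Arthur nilpotent has a \emph{canonical} parabolic reduction (Lemma \ref{lem:weil}).

To exploit this we need traces that depend only on the underlying set of a fixed locus. That the traces in question should behave like D-modules is the point of view of \cite{BLR}. Relative crystals along a parabolic, namely the Jacobson--Morozov one, are also used in \cite{GLR2}. The decomposition by weights in \S\ref{ss:sod} is of a kind familiar from \cite{HL}.

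\subsubsection{} On the analytic side, the removal of leading exponents by Eisenstein series is adapted from Franke \cite{Fr}. The control of global exponents by Jacquet modules at one place appears, for instance, in \cite{Mi}. Lemmas \ref{lem:data} and \ref{lem:jacquet} belong to the theory of \cite{KL}, and we prove them in the form needed here. Springer fibers also govern the unramified Borel spectrum in \cite{KO}.

\subsection{Conventions}

\subsubsection{} In order to treat Levi subgroups, we allow $G$ to be split reductive, except in \S\ref{ss:level}, \S\ref{ss:disc} and the last step of \S\ref{ss:can}. We write $\cC(M)$ when the group varies. Fix $T\subset B$, with Weyl group $W$ and simple roots $\Delta$. The letters $\fg,\fp,\fm,\fu$ denote Lie algebras on the \emph{dual} side, and we identify $\fg\simeq\fg^*$ invariantly.

We fix a $W$-invariant inner product on $\fa^*=X^*(T)_{\mathbb R}=X_*(\Td)_{\mathbb R}$ and put $\fa_M^*=X^*(M)_{\mathbb R}\subset\fa^*$. The character $|\lambda|$ has Satake parameter $r^{-\lambda}$.

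\subsubsection{} Write $\cA_s$ for the generalized eigenspace with Satake parameter $s$. Write $\cC^\wedge_s$ for the completion of $\cC$ whose continuous dual is $\cA_s$. Annihilators in $\cA$ are denoted by $\perp$.

\section{Langlands data}

This section collects the linear algebra used on both sides of the comparison.
\begin{itemize}
\item In \S\ref{ss:data} we attach a parabolic to a pair $(s,A)$, and show that it is preserved by global monodromy.
\item In \S\ref{ss:jacquet} we bound the Jacquet modules of representations killed by $\cH_Y$.
\end{itemize}

\subsection{The canonical parabolic}\label{ss:data}

\subsubsection{} For semisimple $t\in\Md$, define $\lambda(t)\in\fa^*_M$ by $|\chi(t)|=r^{-\langle\chi,\lambda(t)\rangle}$ for all characters $\chi$ of $\Md$. Call $(P,t)$ a \emph{Langlands datum} if
\[
t=c\,r^{h/2}\,r^{-\lambda},
\]
where $(e,h,e^-)$ is a triple in $\fm$, the element $c\in\Md$ is compact and centralizes the triple, and $\lambda=\lambda(t)$ has positive eigenvalues on $\fu$. We take $t$ up to conjugacy in $\Md$, and put $\Or_M=\Md\cdot e$.

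\begin{lemma}\label{lem:data}
(a) For a Langlands datum, $\Or(P,t)=\Gd\cdot e$. The $\fm$-component of any $A\in V(P,t)$ lies in $\overline{\Or_M}$, and it lies in $\Or_M$ if and only if $A\in\Or(P,t)$. The elements $A$ with this property form one orbit of $Z_{\Pd}(t)$.

(b) Let $s$ be semisimple and $A\in V(G,s)$. There is a unique parabolic $\Pd(s,A)\subset\Gd$ with the following properties. It contains $s$, and its Lie algebra contains $A$. Moreover, if $\Pd$ is its standard conjugate and $t$ is the class of $s$ in its Levi quotient, then $(P,t)$ is a Langlands datum with $A\in\Or(P,t)$.
\end{lemma}

\subsubsection{Proof} Decompose $\fg$ under the commuting elements $c$, $h$, $\lambda$. The $r$-eigenspace of $t$ is given by $c=1$ and $h=2+2\lambda$. Hence, with subscripts denoting $h$-weights,
\[
V(P,t)=\fm_2^c\oplus\fu^{t=r},\qquad \fu^{t=r}\subset\fg_{\ge3}.
\]
Recall that $\fg_{\geq2}\subset\overline{\Gd e}$, and that an element of $\fg_{\ge2}$ lies in $\Gd e$ exactly when its component in $\fg_2$ belongs to a triple with neutral element $h$ \cite[\S3.4, \S4.1]{CM}. The third member of such a triple is unique. For a component in $\fm_2^c$ it therefore lies in $\fm^c$. Applying the same facts to $\fm$ and $\fm^c$ gives the first two assertions of (a). It also shows that the components in question form one orbit of $Z_{\Md}(c,h)=Z_{\Md}(t)$.

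The map $\operatorname{ad}e:\fu^{t=1}\to\fu^{t=r}$ is onto, because it raises $h$-weights from $2\lambda>0$ to $2\lambda+2$. So the orbit of $e$ under the unipotent group $\exp(\fu^{t=1})$ is open and closed in $e+\fu^{t=r}$. This proves (a).

For (b), choose a triple $(A,h,A^-)$ with $\Ad(s)h=h$ and $\Ad(s)A^-=r^{-1}A^-$. Then $s\,r^{-h/2}$ centralizes the triple, and so do the factors of its polar decomposition $c\,r^{-\lambda}$. Define $\Pd(s,A)$ by
\begin{equation}\label{eq:parabolic}
\operatorname{Lie}\Pd(s,A)=\fg_{\lambda\ge0}.
\end{equation}
It has the required properties. Two choices of triple are conjugate under the unipotent radical of $Z_{\Gd}(s,A)$ \cite[\S2.4]{KL}. On the Lie algebra of this radical we have $\lambda=h/2>0$, so \eqref{eq:parabolic} does not depend on the choice.

Conversely, take any parabolic with the stated properties. By (a) we can conjugate it to $\Pd$ in such a way that $(s,A)$ becomes $(t,e)$. Then it is given by \eqref{eq:parabolic}.

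\qed[Lemma \ref{lem:data}]

\begin{lemma}\label{lem:weil}
Let $\sigma$ be a Weil $\Gd$-local system on $X$, and let $A$ be a Frobenius-invariant section of $\fg_\sigma(1)$. Trivialize the fiber at a geometric point over $x$, and let $s$ be the semisimple part of the geometric Frobenius at $x$. Then $A\in V(G,s)$, and $\sigma$ maps the whole Weil group into $\Pd(s,A)$.
\end{lemma}

\subsubsection{Proof} The first assertion restates the invariance of $A$. Choose $h$ and $\lambda$ as in \eqref{eq:parabolic}, and put $w=2\log_r|s|=h-2\lambda$.

By \cite[VII.6--VII.8]{LL} and \cite[3.4.1]{De}, every Weil local system on $X$ has an increasing filtration by real weights. On the fiber it is the filtration by the eigenvalues of $w$. Applying this to all representations of $\Gd$, we see that $\sigma$ takes values in the parabolic with Lie algebra $\fg_{w\le0}$.

The image of $\sigma$ also preserves the line through $A$. So it lies in the Jacobson--Morozov parabolic, whose Lie algebra is $\fg_{h\ge0}$. The intersection of two parabolics is connected, and on the Lie algebra of this intersection $2\lambda=h-w\ge0$.

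\qed[Lemma \ref{lem:weil}]

\subsection{Jacquet modules}\label{ss:jacquet}

\subsubsection{} Let $\cO(\Td)\subset\cH$ be the Bernstein subalgebra. Its eigenvalues on the Iwahori invariants of a representation are the unramified characters occurring in the normalized Jacquet module along $B$ \cite{Ca}. Put
\[
\Sigma_Y=\{t\in\Td: V(B,t)\not\subset Y\}.
\]
The space $V(B,t)$ is a sum of root spaces and can only grow under specialization, so $\Sigma_Y$ is Zariski closed. For the same reason $\{s:\Or(s)\not\subset Y\}$ is closed in $\Gd/\!/\Gd$.

\begin{lemma}\label{lem:jacquet}
The eigenvalues of $\cO(\Td)$ on any $\cH/\cH_Y$-module lie in $\Sigma_Y$.
\end{lemma}

\subsubsection{Proof} It suffices to treat $L(s)$ with $\Or(s)\not\subset Y$. Indeed, $\dim L(s)\le|W|$, so it then follows that $\theta^{|W|}\in\cH_Y$ whenever $\theta$ vanishes on $\Sigma_Y$.

Let $v$ and $v^\vee$ be the spherical vector and covector of $L(s)$. They generate $L(s)$ and its dual over $\cO(\Td)$. Hence the eigenvalues on $L(s)$ form the support of the functional $\theta\mapsto v^\vee(\theta v)$. By Macdonald's formula \cite{Ca}, this functional is a nonzero multiple of
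\begin{equation}\label{eq:mac}
\theta\longmapsto\sum_{w\in W}w\Big(\theta\prod_{\alpha>0}\frac{1-re^{\alpha}}{1-e^{\alpha}}\Big)(s),
\end{equation}
where $\alpha$ runs over roots of $\Gd$.

Choose $A\in V(G,s)\cap\Or(s)$. It defines a vector field on the flag variety of $\Gd$, which $s$ scales by $r$. The Koszul complex of this vector field is therefore $s$-equivariant, after twisting its terms by powers of $r$. For $\theta=e^\nu$, the expression \eqref{eq:mac} is the Lefschetz number of $s$ on this complex tensored with the line bundle of weight $\nu$.

By the localization formula, \eqref{eq:mac} is a sum over the components of the fixed locus of $s$. A component on which $s$ has image $t$ in the abstract Cartan contributes a functional supported at $t$. The contribution vanishes unless the vector field has a zero on that component. If it has one, then $V(B,t)$ contains a conjugate of $A$, so $t\in\Sigma_Y$.

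\qed[Lemma \ref{lem:jacquet}]

\section{Arthur's filtration at arbitrary level}

Here we prove Theorems \ref{thm:level} and \ref{thm:disc}.
\begin{itemize}
\item In \S\ref{ss:review} we recall what we need about automorphic forms.
\item In \S\ref{ss:tempered} we relate tempered forms to the spectrum of $L^2$, and describe the leading exponents of an arbitrary form.
\item In \S\ref{ss:level} and \S\ref{ss:disc} we deduce the two theorems.
\end{itemize}

\subsection{Review of automorphic forms}\label{ss:review}

\subsubsection{Finiteness}\label{s:fg} The $\cZ$-module $\cC$ is finitely generated \cite{Xu}. (For reductive $G$, apply this modulo a central lattice at $x$ and use the grading by degree.) A finitely generated $\cZ$-module embeds in the product of its finite-dimensional quotients. Therefore a submodule of $\cC$ is determined by its annihilator in $\cA$.

\subsubsection{Growth}\label{s:growth} By the \emph{cuspidal exponents} of $f\in\cA$ we mean the real parts $\mu\in\fa_L^*\subset\fa^*$ of the central characters in the cuspidal components of its normalized constant terms. Here $L$ runs over standard Levi subgroups. A nonzero form has at least one cuspidal exponent \cite[\S I.3]{MW}. If $(P,t)$ is an exponent of $f$, then $\lambda(t)$ is the projection to $\fa_M^*$ of a cuspidal exponent.

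Call $f$ \emph{tempered} if its cuspidal exponents lie in $-\mathbb R_{\ge0}\Delta$. This is a growth condition, and it does not say that the local components are tempered.

Let $d(g)=1+\min_{\gamma\in G(F)}\log\|\gamma g\|$ for a standard height, and let $H_k=d^{-k}L^2$. By \cite[I.4.1, I.4.11]{MW}:
\begin{itemize}
\item a tempered form lies in $H_{-k}$ for some $k$;
\item a discrete form with unitary central character is tempered, and for semisimple $G$ it lies in every $H_k$.
\end{itemize}

\subsubsection{Eisenstein series}\label{s:eis} Let $\varphi$ be any automorphic form on $U(\mathbb A)M(F)\backslash G(\mathbb A)$. By \cite[Theorem 2.3 and \S6]{BL}, the Eisenstein series $E(\varphi,z)$ is meromorphic on the torus of unramified characters $z$ of $M(\mathbb A)$.

Its cuspidal components are sums of meromorphic terms, indexed by certain $w\in W$ that keep the positive roots of $M$ positive. The term of $w$ has cuspidal exponents $w(\mu+\operatorname{Re}z)$, with $\mu$ a cuspidal exponent of $\varphi$. The terms with $w=1$ are the cuspidal components of $z\varphi$.

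\subsubsection{The Langlands retraction}\label{s:retraction} For $\mu\in\fa^*$, let $\mu_+$ be the nearest dominant vector. Then $\mu_+-\mu$ is a nonnegative combination of simple roots orthogonal to $\mu_+$. Moreover, $|\mu_+|$ is the maximum of $\langle\mu,y\rangle$ over dominant $y$ with $|y|\le1$. If $\mu_+\neq0$, the maximum is attained only at $y=\mu_+/|\mu_+|$.

\subsubsection{} The remaining input concerns discrete Satake parameters.

\begin{theorem}[{\cite[\S1.4 and \S5]{OAI1}}]\label{thm:A}
Let $M$ be split reductive. The Satake parameter at $x$ of a discrete automorphic form on $M$, of level $D$ and with unitary central character, lies in $R_{\Or_M}$ for some nilpotent orbit $\Or_M\subset\fm$.
\end{theorem}

In \cite{OAI1} this is proved for every dominant eigenvalue of the Bernstein subalgebra on the discrete spectrum, and a spherical module has such an eigenvalue. An independent proof for $D=0$, under (GL), is given in \S\ref{s:A-level-one}.

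Combined with Langlands' spectral decomposition \cite[Chapter VI]{MW}, the theorem shows that the spectrum of $\cZ$ on $L^2$ lies in $\bigcup R_\Or$. In particular $L^2=\bigoplus L^2_\Or$. The same holds for every Levi subgroup.

\subsection{Tempered forms and leading exponents}\label{ss:tempered}

\begin{proposition}\label{prop:tempered}
Let $f\in\cA_s$ be tempered and nonzero. Then $s\in R_\Or$ for some $\Or$, which is necessarily $\Or(s)$. If $\Or\not\subset Y$, then $f$ annihilates $\cC\cap L^2_Y$.
\end{proposition}

\subsubsection{Proof} Let $T=(T_1,\dots,T_n)$ be self-adjoint generators of $\cZ$. Each $T_j$ changes $d$ by a bounded amount. So $T_j$ is bounded on every $H_k$, and its iterated commutators with $d$ are bounded on $L^2$. Duhamel's formula, together with duality for $k<0$, gives
\[
\|e^{i\xi\cdot T}\|_{H_k\to H_k}\le C_k(1+|\xi|)^{|k|},\qquad \xi\in\mathbb R^n,\ k\in\mathbb Z.
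\]
Hence, for $\psi\in C_c^\infty(\mathbb R^n)$, the operator $\psi(T)=\int\hat\psi(\xi)e^{i\xi\cdot T}d\xi$ acts compatibly on all the $H_k$.

The form $f$ lies in some $H_{-k}$, and $e^{i\xi\cdot T}f$ is $e^{i\xi\cdot T(s)}$ times a polynomial in $\xi$. The estimate forces $T(s)$ to be real. It follows that $\psi(T)f=f$ whenever $\psi=1$ near $T(s)$. For such $\psi$ and $u\in\cC$,
\[
\langle u,f\rangle=\langle\psi(T^{\mathrm t})u,f\rangle .
\]
Transposition inverts Satake parameters, and each $R_\Or$ is stable under inversion.

If $s$ lay in no $R_\Or$, we could choose $\psi$ vanishing on all the compact sets $T(R_\Or)$, and $f$ would be zero. So $s\in R_\Or$ for some $\Or$, and $\Or=\Or(s)$ by Lemma \ref{lem:data}(a). If $\Or\not\subset Y$, choose $\psi$ vanishing on $T(R_{\Or'})$ for all $\Or'\subset Y$. Then $\psi(T^{\mathrm t})$ kills $L^2_Y$.

\qed[Proposition \ref{prop:tempered}]

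\subsubsection{}\label{s:leading} Let $f\in\cA$ be nonzero. Among the vectors $\mu_+$, for $\mu$ a cuspidal exponent of $f$, choose one of maximal length and call it $\lambda$. Let $P=MU$ be the standard parabolic for which $\Delta_M$ consists of the simple roots orthogonal to $\lambda$. Put
\[
\varphi=\sum_{\lambda(t)=\lambda}f_{P,t}.
\]
Note that $\lambda=0$ exactly when $f$ is tempered.

\begin{lemma}\label{lem:leading}
The cuspidal components of $\varphi$ are exactly those cuspidal components of $f$ whose exponent satisfies $\mu_+=\lambda$. Every pair $(P,t)$ occurring in $\varphi$ is a Langlands datum.
\end{lemma}

\subsubsection{Proof} A cuspidal exponent $\mu$ of $\varphi$ satisfies $\langle\mu,\lambda\rangle=|\lambda|^2$. By \S\ref{s:retraction} and the maximality of $|\lambda|$, we get $\mu_+=\lambda$.

Conversely, let $\mu\in\fa_L^*$ be a cuspidal exponent of $f$ with $\mu_+=\lambda$. Then $\lambda-\mu\in\mathbb R_{\ge0}\Delta_M$. For a simple root $\alpha\notin\Delta_M$ we get $\langle\mu,\alpha\rangle\ge\langle\lambda,\alpha\rangle>0$, so $\alpha$ is not a root of $L$. Thus $L\subset M$, and $\mu$ projects to $\lambda$.

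It follows that $|\lambda|^{-1}f_{P,t}$ is tempered as a form on $M$. Proposition \ref{prop:tempered} for $M$ shows that $t\,r^\lambda$ lies in some $R_{\Or_M}$.

\qed[Lemma \ref{lem:leading}]

\subsection{Proof of Theorem \ref{thm:level}}\label{ss:level}

\subsubsection{} We shall prove the inclusions
\begin{equation}\label{eq:cycle}
(\cC\cap L^2_Y)^\perp\ \subset\ \cC_Y^\perp\ \subset\ \cA^Y\ \subset\ (\cC\cap L^2_Y)^\perp .
\end{equation}
By \S\ref{s:fg} they imply (a) and (c).

The orbit $\Or(s)$ is unchanged by inverting $s$, by multiplying it by a central element, or by applying an automorphism of $\mathbb C$. Hence $\cH_Y$ is defined over $\mathbb Q$, and it is stable under transposition and under taking adjoints.

\subsubsection{The first inclusion, and density} Let $J=1_K\cH_Y1_K\subset\cZ$. This is the ideal of the closed set $\{s:\Or(s)\not\subset Y\}$. That set contains $R_\Or$ when $\Or\not\subset Y$, and is disjoint from $R_\Or$ when $\Or\subset Y$.

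Let $g\in L^2_\Or$ with $\Or\not\subset Y$, and let $b\in\cH_Y$. Then $1_Kbb^*1_K$ lies in $J$, so it kills $g$, and therefore $b^*g=0$. Thus $g$ is orthogonal to $\cC_Y$. This shows $\cC_Y\subset L^2_Y$, which gives the first inclusion.

If $g\in L^2_Y$ is orthogonal to $J\cC\subset\cC_Y$, then its spectral measure is supported on the zero set of $J$. So $g=0$. This proves (b).

\subsubsection{The second inclusion} Let $f\in\cC_Y^\perp$. Then $\cH_Yf=0$. Let $\pi$ be the representation of $G(F_x)$ generated by $f$. Its Iwahori invariants are $\cH f$, which is killed by $\cH_Y$.

Let $(P,t)$ be an exponent of $f$. Taking the constant term along $P$ and restricting to a translate of $M(\mathbb A)$ factors through the Jacquet module of $\pi$ along $P$. So that Jacquet module has the spherical representation with parameter $t$ as a subquotient. By exactness and transitivity of Jacquet functors, some $\Md$-conjugate $t'\in\Td$ of $t$ is an eigenvalue on $\cH f$.

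Lemma \ref{lem:jacquet} gives $V(B,t')\not\subset Y$. Since $V(B,t')\subset V(P,t')$, we obtain $\Or(P,t)\not\subset Y$.

\subsubsection{The third inclusion} Let $f\in\cA^Y$ be nonzero, and take $\lambda$, $P$, $\varphi$ as in \S\ref{s:leading}. Each $(P,t)$ occurring in $\varphi$ is a Langlands datum with $\Or(P,t)\not\subset Y$.

Suppose that $\operatorname{Re}z=-\lambda$ and that $z$ avoids the poles. The cuspidal exponents of $E(\varphi,z)$ have the form $w(\mu-\lambda)$, with $\mu-\lambda\in-\mathbb R_{\ge0}\Delta_M$. Since $w$ keeps $\Delta_M$ positive, $E(\varphi,z)$ is tempered. Its Satake parameters lie in the sets $R_{\Or(P,t)}$. By Proposition \ref{prop:tempered},
\[
\langle u,E(\varphi,z)\rangle=0\qquad\text{for all }u\in\cC\cap L^2_Y .
\]
By meromorphy this holds identically in $z$.

Restrict $E(\varphi,z)$ to a generic one-parameter subgroup, and let $E_0\in\cA$ be the constant coefficient of its Laurent expansion at $z=1$. Then $E_0$ annihilates $\cC\cap L^2_Y$. By the first two inclusions, $E_0\in\cA^Y$. It therefore suffices to treat $f-E_0$ in place of $f$.

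\subsubsection{} It remains to see that this replacement terminates. Cuspidal components are computed by finite sums, so they commute with taking Laurent coefficients. The terms of $E_0$ with $w=1$ are the cuspidal components of $\varphi$. The other terms have exponents $w\mu$, where $w\neq1$ keeps $\Delta_M$ positive. For such $w$ and any dominant unit vector $y$,
\[
\langle w\mu,y\rangle\le\langle w\lambda,y\rangle<|\lambda| .
\]
The second inequality is strict because $w\notin W_M$, so that $w\lambda$ is not dominant. Hence $|(w\mu)_+|<|\lambda|$.

By Lemma \ref{lem:leading}, passing from $f$ to $f-E_0$ removes $\lambda$ from the set of retractions of cuspidal exponents, and adds only shorter vectors. All cuspidal exponents stay in the finite union of the $W$-orbits of the original ones. So we reach zero after finitely many steps. This proves \eqref{eq:cycle}.

\subsubsection{} For (d), rationality follows from that of $\cH_Y$. By (a), it remains to check that $L^2_\Or$ does not depend on $x$.

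Consider a representation in the spectral decomposition of $L^2$. Its Satake parameters $s_y$, for $y\notin D$, are those of a cusp form on a Levi subgroup twisted by an unramified character. By \cite{VL} they come from a Weil local system. The irreducible constituents of this local system, in any representation of $\Gd$, are pure \cite{LL}. So the conjugacy class of $2\log_{q_y}|s_y|$ does not depend on $y$. This class is that of $h$, and it determines $\Or$.

\qed[Theorem \ref{thm:level}]

\subsection{Proof of Theorem \ref{thm:disc}}\label{ss:disc}

\subsubsection{} Write $N=\gr_\Or\cC$, and let $N_0$ be its $\cZ$-finite part. The image of $N_0$ consists of square-integrable automorphic forms, so it lies in $L^2_{\mathrm{disc}}$. The space $L^2_\Or$ is stable under complex conjugation, and the eigenspaces of $\cZ$ in it are finite-dimensional. So for surjectivity it suffices to show that an eigenvector $f\in L^2_\Or$ which pairs to zero with $N_0$ vanishes. Let $s\in R_\Or$ be the parameter of $f$.

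Put $\mathcal T=\cA_s\cap\cA^{\partial\Or}$. Every pair $(P,t)$ over $s$ has $\Or(P,t)\subset\overline\Or$, so $\cA_s\cap\cA^{\overline\Or}=0$. By Theorem \ref{thm:level}(c), $\mathcal T$ is the continuous dual of $N^\wedge_s$, and $f\in\mathcal T$.

\subsubsection{} Every nonzero form in $\mathcal T$ is tempered. Indeed, let $(P,t)$ be a Langlands datum attached to it by Lemma \ref{lem:leading}, with $t=c\,r^{h/2}r^{-\lambda}$. Then $\Or(P,t)=\Or$. Since $s\in R_\Or$, the element $2\log_r|s|$ is conjugate both to $h$ and to $h-2\lambda$. As $\lambda$ is orthogonal to $h$, comparing lengths gives $\lambda=0$.

Let $\mathfrak n_s\subset\cZ$ be the maximal ideal of $s$. The module $N/N_0$ has no nonzero $\cZ$-finite vectors, so the continuous dual of its completion is equal to $\mathfrak n_s$ times itself. This dual contains $f$. Hence $f=\sum T_jg_j$ with $T_j\in\mathfrak n_s$ and $g_j\in\mathcal T$.

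The $T_j$ are normal and kill $f$, so $T_j^*f=0$. By \S\ref{s:growth} the Hermitian products in the following line converge absolutely:
\[
\|f\|^2=\sum_j(T_jg_j,f)=\sum_j(g_j,T_j^*f)=0 .
\]

\qed[Theorem \ref{thm:disc}]

\section{Traces of Eisenstein functors}

From now on $D=0$, hypothesis (GL) holds, and $\overline{\mathbb Q}_\ell$ is identified with $\mathbb C$. Our aim is to compute the annihilator of $\cC^\can_Y$.
\begin{itemize}
\item In \S\ref{ss:spectral} we recall the spectral description of $\cC$ and state the classification theorem.
\item In \S\ref{ss:sod} we express traces for a Levi subgroup in terms of a flag bundle.
\item In \S\ref{ss:loc} we localize to fixed points and prove the classification theorem.
\item In \S\ref{ss:can} we deduce Theorem \ref{thm:can}.
\end{itemize}

\subsection{Review of the spectral side}\label{ss:spectral}

\subsubsection{}\label{s:inputs} Let $\LS_{\Gd}$ be the formal stack of local systems with restricted variation on $X_{\overline{\mathbb F}_q}$ \cite{AGKRRV1}, with its Frobenius automorphism $\phi$. Put
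\[
\bI=\bI(G)=\ICoh_\Nilp(\LS_{\Gd}),\qquad \bI(G)_Y=\ICoh_Y(\LS_{\Gd}).
\]
We use singular support on formal stacks as in \cite[\S21]{AGKRRV1}, and write $\Tr$ for the trace of $\phi$. We need the following results, for $G$ and its Levi subgroups.
\begin{itemize}
\item[(i)] The Langlands equivalence \cite{GR,OAI3} and the trace theorem \cite{AGKRRV3} give $\Tr(\bI(G))\simeq\cC(G)$. The algebra $\cZ$ acts through evaluation of local systems at $x$ (see \cite[\S0.3]{GLR2}).
\item[(ii)] Consider $\LS_{\Md}\xleftarrow{\mathsf q}\LS_{\Pd}\xrightarrow{\mathsf p}\LS_{\Gd}$. The equivalence matches $\mathsf p_*\mathsf q^*$ with the normalized $!$-Eisenstein functor, up to a central translation on $\mathrm{Bun}_M$ \cite[\S1]{GR}. This identification is Frobenius-equivariant by transport of structure. Local terms commute with pullback and $!$-pushforward \cite{GV}. So the induced map
\[
\Eis_P:\cC(M)\to\cC(G)
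\]
is the transpose of the normalized constant term, up to a $\cZ_M$-linear automorphism of $\cC(M)$.
\item[(iii)] The complexes $\cC^\can_Y=\Tr(\bI(G)_Y)$ are concentrated in degree zero, and the maps between them are injective \cite[\S0.4.5]{GLR2}. Write $\gr^\can_\Or\cC$ for the subquotients.
\end{itemize}

\subsubsection{Remark} In (ii) we normalize so that the class $t\in\Md/\!/\Md$ of geometric Frobenius at $x$ corresponds to the exponent $(P,t)$. The standard conventions leave only one alternative, namely $(P,t^{-1})$, and the choice is the same for all $G$ and $X$. The case $G=\mathrm{SL}_2$, $X=\mathbb P^1$ excludes this alternative. There the constant function annihilates $\cC^\can_{\{0\}}$, because that module is generated by a Whittaker Poincar\'e function \cite{GLR1}. With the other normalization, part (a) below and \S\ref{s:sl2} would show that it does not.

\begin{theorem}\label{thm:class}
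Let $s\in\Gd/\!/\Gd$.
\begin{itemize}
\item[(a)] If $(P,t)$ lies over $s$ and $\Or(P,t)\subset Y$, then $\Eis_P$ maps $\cC(M)^\wedge_t$ into $(\cC^\can_Y)^\wedge_s$.
\item[(b)] For every orbit $\Or$, the maps $\Eis_P$ induce an isomorphism
\[
\bigoplus_{(P,t)}\big(\gr^\can_{\Or_M}\cC(M)\big)^\wedge_t\ \xrightarrow{\ \sim\ }\ \big(\gr^\can_\Or\cC(G)\big)^\wedge_s ,
\]
where $(P,t)$ runs over the Langlands data over $s$ with $\Or(P,t)=\Or$.
\end{itemize}
\end{theorem}

\subsubsection{Singular support as support} Let $\bG$, $\bP$, $\mathbf M$ be the products of copies of $\Gd$, $\Pd$, $\Md$ indexed by the geometric points over $x$. Frobenius permutes the factors. Write $\mathbf g$, $\mathbf p$ for the Lie algebras of the first two.

Let $\mathcal U$ be the completion of $\LS_{\Gd}(X-x)$ along $\LS_{\Gd}$. It is formally smooth, since $X-x$ is affine. The stack $\LS_{\Gd}$ is the derived zero locus of the logarithm of local monodromy, which is a $\phi$-equivariant map $\mathcal U\to\mathbf g(-1)/\bG$. By \cite[\S9]{AG}, $\bI$ is therefore a module over $\QCoh(\cB)$, compatibly with $\phi$, where
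\[
\cB=\Big(\mathcal U\underset{B\bG}{\times}\mathbf g^*(1)/\bG\Big)\Big/\mathbb G_m .
\]
The group $\mathbb G_m$ acts by dilation, and its characters act on $\bI$ by even shifts. Singular support becomes ordinary support in $\cB$.

\subsubsection{Enhanced traces}\label{s:enh} A dualizable $\QCoh(\cB)$-module $\mathbf E$ with a compatible Frobenius has an enhanced trace $\tr(\mathbf E)\in\QCoh(\cB^\phi)$, whose sections are $\Tr(\mathbf E)$. See \cite{GKRV}, and \cite[\S7]{AGKRRV1} for formal stacks. The sheaf $\tr(\mathbf E)$ is the relative trace of the automorphism that Frobenius induces on the base change of $\mathbf E$ to $\cB^\phi$. In particular it is multiplicative for tensor products over $\QCoh(\cB)$, and it commutes with further base change. For the subcategory of $\QCoh(\cB)$ with a given closed support, it is the local cohomology of $\cO$ along that support.

The stack $\cB^\phi$ has a coordinate $a\in\mathbb G_m$ coming from $B\mathbb G_m$. Since even shifts have trace $1$, the sheaf $\tr(\bI)$ is supported where $a=1$. It is also supported over $\Nilp$. The points of this locus are the pairs $(\sigma,A)$ of Lemma \ref{lem:weil}, that is, the arithmetic Arthur parameters considered in \cite{BLR}.

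\subsection{A semi-orthogonal decomposition}\label{ss:sod}

\subsubsection{} Fix $P$, and consider the flag bundle
\[
\pi:\cF=\cB\underset{B\bG}{\times}B\bP\to\cB .
\]
For closed $Z\subset\cF$, let $\bQ_Z$ be the category of quasi-coherent sheaves on $\cF$ supported on $Z$. Let $\bD_Z$ be the category of right D-modules on $\cF$ \emph{relative to} $\cB$, supported on $Z$. Induction and de Rham pushforward factor $\pi_*$ as
\[
\bQ_Z\xrightarrow{\ \mathrm{ind}\ }\bD_Z\longrightarrow\QCoh(\cB).
\]
Both functors are $\QCoh(\cB)$-linear and preserve compactness. All tensor products of categories below are over $\QCoh(\cB)$.

\subsubsection{} A reduction of a local system is determined by its fiber at one point. So the proper map $\mathsf p$ factors through a closed embedding
\[
i:\LS_{\Pd}\to\LS_{\Gd}\underset{B\bG}{\times}B\bP .
\]
The category $\ICoh_\Nilp$ of the target is $\bI\otimes\QCoh(\cF)$. Put $\kappa=i_*\mathsf q^*$.

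Let $Y'$ be a closed invariant subset of the nilpotent cone of $\fm$. Define a closed, $\phi$-stable subset $Z(Y')\subset\cF$ by the following conditions:
\begin{itemize}
\item the point $(\sigma,A)$ lies in $\Nilp$;
\item the flag comes from a reduction of $\sigma$ to $\Pd$;
\item $A$ lies in $\fp$, and its image in $\fm$ lies in $Y'$.
\end{itemize}

\begin{proposition}\label{prop:sod}
The functors $\kappa$ and $\mathrm{ind}$ induce isomorphisms
\[
\Tr\big(\bI(M)_{Y'}\big)\xrightarrow{\ \sim\ }\Tr\big(\bI\otimes\bQ_{Z(Y')}\big)\xrightarrow{\ \sim\ }\Tr\big(\bI\otimes\bD_{Z(Y')}\big).
\]
The first is $\cZ_M$-linear, and the composite to $\Tr(\bI)$ is $\Eis_P$.
\end{proposition}

\subsubsection{Proof} The last sentence holds because $\kappa$ is $\Rep(\mathbf M)$-linear and $\pi_*\kappa=\mathsf p_*\mathsf q^*$.

The map $\mathsf q$ is quasi-smooth and $i$ is proper, so $\kappa$ preserves compactness. Their singular codifferentials are induced by $\fm^*\to\fp^*\leftarrow\fg^*$. By the results of \cite[\S8.4]{AG} on quasi-smooth pullback and proper pushforward, $\kappa$ takes $\bI(M)_{Y'}$ into $\bI\otimes\bQ_{Z(Y')}$. By the same results, the objects $\kappa(\cG)\otimes V$ with $V\in\Rep(\bP)$ generate that category. Each $V$ is filtered by representations of $\mathbf M$, so the image of $\kappa$ already generates. Consequently the image of $\mathrm{ind}\circ\kappa$ generates $\bI\otimes\bD_{Z(Y')}$.

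\subsubsection{} Choose a central cocharacter of $\Md$ with positive weights on $\fu$. It splits $\bI(M)_{Y'}$ into Frobenius-stable summands indexed by weights $n\in\mathbb Z$.

The map $\mathsf q$ factors into stages whose fibers are modeled on the complexes $R\Gamma(X,\fu')[1]$, for abelian subquotients $\fu'$ of $\fu$. Therefore $\mathsf q_*\cO$ has weights $\le0$, and its part of weight zero is $\cO$. The relative tangent complex of $i$ is
\[
\mathcal N=R\Gamma_c\big(X-x,(\fg/\fp)_\sigma\big).
\]
It is filtered by pullbacks of complexes of negative weight.

The monad $i^!i_*$ has an exhaustive increasing filtration with graded pieces $\Sym^j\mathcal N\otimes(-)$ \cite[Chapter 9]{GRo}. Let $\cG$ and $\cG'$ be compact, of weights $n$ and $n'$. Then $\Hom(\kappa\cG,\kappa\cG')$ is filtered with graded pieces
\[
\Hom\big(\cG,\ \cG'\otimes\mathsf q_*\Sym^j\mathcal N\big),\qquad j\ge0 .
\]
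For $j>0$ the sheaf $\mathsf q_*\Sym^j\mathcal N$ has negative weights. Hence $\Hom(\kappa\cG,\kappa\cG')$ vanishes if $n>n'$, and equals $\Hom(\cG,\cG')$ if $n=n'$.

The monad of $\mathrm{ind}$ is filtered by the functors $\Sym^j(\mathbf g/\mathbf p)\otimes(-)$, and $\mathbf g/\mathbf p$ also has negative weights. So the same conclusion holds for $\mathrm{ind}\circ\kappa$.

Thus both target categories have Frobenius-stable semi-orthogonal decompositions, whose pieces are the weight summands of $\bI(M)_{Y'}$. Traces are additive for finite decompositions and commute with increasing unions, so the result follows.

\qed[Proposition \ref{prop:sod}]

\subsection{Proof of Theorem \ref{thm:class}}\label{ss:loc}

\subsubsection{} Let $S_0\subset\cB^\phi$ be the closed set of arithmetic Arthur parameters whose Frobenius at $x$ has semisimple class $s$. It is of finite type. Let $S$ be the completion of $\cB^\phi$ along it. For $\mathcal K\in\QCoh(S)$, define $\Phi(\mathcal K)$ to be the derived completion at $s$ of
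\[
\Gamma\big(\cB^\phi,\ R\Gamma_{S_0}\tr(\bI)\otimes\mathcal K\big).
\]
Derived completion depends only on local cohomology. So \S\ref{s:enh} gives
\[
\Tr(\bI\otimes\mathbf E)^\wedge_s\simeq\Phi\big(\tr(\mathbf E)|_S\big).
\]
On the finitely generated modules in the theorem, derived and ordinary completion agree.

\subsubsection{} The pullback $\cF_S$ is a flag bundle over $S$ with an automorphism $g$ induced by Frobenius. For any closed $g$-stable $Z\subset\cF_S$, we have relative traces
\[
\tau_\bQ(Z)\to\tau_\bD(Z)\to\cO_S
\]
of $g$ on $\bQ_Z$, $\bD_Z$ and $\QCoh(S)$. They take disjoint unions to direct sums. Let $Z^g\subset Z$ be the closed set of fixed points.

\begin{lemma}\label{lem:loc}
(a) The maps $\tau_\bQ(Z^g)\to\tau_\bQ(Z)$ and $\tau_\bD(Z^g)\to\tau_\bD(Z)$ are isomorphisms.

(b) The map $\tau_\bD(Z^g)\to\cO_S$ factors through $R\Gamma_{\pi(Z^g)}\cO_S$. The resulting map is an isomorphism over any open subset of $S$ above which $Z^g\to S$ is injective on geometric points.
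\end{lemma}

\subsubsection{Proof} The factorization exists already at the level of categories. The formal stack $S$ is quasi-smooth, since $\cB$ is formally smooth. So isomorphisms in $\QCoh(S)$ can be tested at geometric points \cite[Lemma 21.4.6]{AGKRRV1}, and we may assume that $S$ is the spectrum of a field.

In that case, by \cite{BZN}, $\tau_\bQ(Z)$ is the cohomology of the structure sheaf of the derived fixed locus with supports in $Z^g$. Likewise $\tau_\bD(Z)$ is the de Rham homology of $Z^g$. This proves (a). In (b), $Z^g$ is empty or a single point, and the assertion follows from Kashiwara's lemma.

\qed[Lemma \ref{lem:loc}]

\subsubsection{} Over $S$, the fixed locus of $Z(Y')$ is a disjoint union of closed sets $Z_t(Y')$. Here $t$ is the class of Frobenius at $x$ in the Levi quotient, and it runs over the finite preimage of $s$ in $\Md/\!/\Md$.

By Lemma \ref{lem:loc}(a), the completion at $s$ of the second isomorphism of Proposition \ref{prop:sod} is a direct sum of maps indexed by $t$. Each of them is therefore an isomorphism. On the $\bQ$-side, $\cZ_M$ acts through functions on $\cF^\phi$, so this decomposition is the one by points of $\operatorname{Spec}\cZ_M$. We obtain
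\begin{equation}\label{eq:key}
\Tr\big(\bI(M)_{Y'}\big)^\wedge_t\ \simeq\ \Phi\big(\tau_\bD(Z_t(Y'))\big).
\end{equation}
This is compatible with inclusions of the sets $Y'$, and with the maps to $\Phi(\cO_S)=\cC^\wedge_s$.

\subsubsection{Proof of (a)} At a point of $Z_t(Y')$, the nilpotent $A$ is conjugate into $V(P,t)$. So if $\Or(P,t)\subset Y$, the image of $Z_t(Y')$ lies in the locus $\{A\in Y\}$. Take $Y'$ to be the whole nilpotent cone. By Lemma \ref{lem:loc}(b), the map from \eqref{eq:key} to $\cC^\wedge_s$ factors through
\[
\Phi\big(R\Gamma_{\{A\in Y\}}\cO_S\big)=(\cC^\can_Y)^\wedge_s .
\]

\subsubsection{Proof of (b)} Let $j$ be the inclusion of the open subset $\{A\notin\partial\Or\}$ of $S$. Let $S_\Or=\{A\in\Or\}$, a closed subset of it. Then
\[
\big(\gr^\can_\Or\cC(G)\big)^\wedge_s\simeq\Phi\big(j_*R\Gamma_{S_\Or}\cO\big).
\]

Let $(P,t)$ be a Langlands datum over $s$ with $\Or(P,t)=\Or$, and put $Z_{P,t}=Z_t(\overline{\Or_M})$. By Lemma \ref{lem:data}(a), the subset $Z_t(\partial\Or_M)$ is exactly the part of $Z_{P,t}$ lying over $\{A\in\partial\Or\}$. Taking cones in \eqref{eq:key} gives
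\[
\big(\gr^\can_{\Or_M}\cC(M)\big)^\wedge_t\simeq\Phi\big(j_*j^*\tau_\bD(Z_{P,t})\big).
\]

We claim that the map
\[
\bigsqcup_{(P,t)}Z_{P,t}|_{S_\Or}\longrightarrow S_\Or
\]
is bijective on geometric points. It is of finite type, so it suffices to consider $\overline{\mathbb Q}_\ell$-points $(\sigma,A)$. A Frobenius-fixed flag is determined by its value at one geometric point over $x$. For a point of the source, that value must be $\Pd(s,A)$, by Lemma \ref{lem:data}(b). This gives injectivity. By Lemma \ref{lem:weil}, $\Pd(s,A)$ does come from a Frobenius-equivariant reduction of $\sigma$. This gives surjectivity.

Since $\pi$ is proper, the images of the finitely many $Z_{P,t}$ partition $S_\Or$ into closed subsets. Lemma \ref{lem:loc}(b) now yields
\[
\bigoplus_{(P,t)}j^*\tau_\bD(Z_{P,t})\ \xrightarrow{\ \sim\ }\ R\Gamma_{S_\Or}\cO .
\]
Applying $\Phi\circ j_*$ gives (b).

\qed[Theorem \ref{thm:class}]

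\subsection{Proof of Theorem \ref{thm:can}}\label{ss:can}

\subsubsection{} Let $(P,t)$ be a Langlands datum. Theorem \ref{thm:class}(a), applied to the group $M$ and its improper parabolic, shows that $\cC(M)^\wedge_t$ equals its own step indexed by $\overline{\Or_M}$. By \S\ref{s:inputs}(iii), it therefore surjects onto $(\gr^\can_{\Or_M}\cC(M))^\wedge_t$. Induction on $Y$, using both parts of Theorem \ref{thm:class}, gives
\begin{equation}\label{eq:span}
(\cC^\can_Y)^\wedge_s=\sum_{\Or(P,t)\subset Y}\Eis_P\big(\cC(M)^\wedge_t\big).
\end{equation}
The sum may be taken either over all pairs $(P,t)$ lying over $s$, or only over the Langlands data among them.

A form $f\in\cA_s$ annihilates the term of $(P,t)$ exactly when $f_{P,t}=0$. So \eqref{eq:span} says that
\begin{equation}\label{eq:annihilator}
(\cC^\can_Y)^\perp=\cA^Y .
\end{equation}

\subsubsection{Theorem \ref{thm:A} at level one}\label{s:A-level-one} Take $Y$ to be the whole nilpotent cone in \eqref{eq:span}. We find that every nonzero $f\in\cA_s$ has an exponent $(P,t)$ which is a Langlands datum.

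Suppose that $f$ is discrete with unitary central character, and hence tempered. The dominant vector $\lambda(t)$ is the projection of a cuspidal exponent $\mu\in-\mathbb R_{\ge0}\Delta$. Therefore
\[
|\lambda(t)|^2=\langle\mu,\lambda(t)\rangle\le0 .
\]
So $\lambda(t)=0$, which forces $P=G$ and $s\in R_{\Or(s)}$. The argument applies equally to each Levi subgroup. It proves Theorem \ref{thm:A} for $D=0$ without using \cite{OAI1}.

\subsubsection{} Finally, let $G$ be semisimple. By \eqref{eq:annihilator} and Theorem \ref{thm:level}(c), the submodules $\cC^\can_Y$ and $\cC_Y$ have the same annihilator. They are equal by \S\ref{s:fg}. Parts (a) and (b) of Theorem \ref{thm:level} now give the two assertions.

\qed[Theorem \ref{thm:can}]

\begin{thebibliography}{AGKRRV3}

\bibitem[AG]{AG} D.~Arinkin and D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

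\bibitem[AGKRRV1]{AGKRRV1} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[AGKRRV3]{AGKRRV3} \bysame, \emph{Automorphic functions as the trace of Frobenius}, arXiv:2102.07906.

\bibitem[Ar]{Ar} J.~Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989).

\bibitem[BL]{BL} J.~Bernstein and E.~Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024).

\bibitem[BLR]{BLR} D.~Beraldo, K.~Lin and W.~Reeves, \emph{Coherent sheaves, sheared D-modules, and Hochschild cochains}, arXiv:2410.10692.

\bibitem[BZN]{BZN} D.~Ben-Zvi and D.~Nadler, \emph{Nonlinear traces}, arXiv:1305.7175.

\bibitem[Ca]{Ca} W.~Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).

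\bibitem[CM]{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Fr]{Fr} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem[GKRV]{GKRV} D.~Gaitsgory, D.~Kazhdan, N.~Rozenblyum and Y.~Varshavsky, \emph{A toy model for the Drinfeld--Lafforgue shtuka construction}, arXiv:1908.05420.

\bibitem[GLR1]{GLR1} D.~Gaitsgory, V.~Lafforgue and S.~Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

\bibitem[GLR2]{GLR2} \bysame, \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

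\bibitem[GRo]{GRo} D.~Gaitsgory and N.~Rozenblyum, \emph{A study in derived algebraic geometry, Volume II}, Amer. Math. Soc., 2017.

\bibitem[GV]{GV} D.~Gaitsgory and Y.~Varshavsky, \emph{Local terms for the categorical trace}, arXiv preprint.

\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem[KO]{KO} D.~Kazhdan and A.~Okounkov, \emph{On the unramified Eisenstein spectrum}, arXiv:2203.03486.

\bibitem[LL]{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Mi]{Mi} S.~D.~Miller, \emph{Residual automorphic forms and spherical unitary representations of exceptional groups}, Ann. of Math. 177 (2013).

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

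\bibitem[OAI1]{OAI1} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, 2026, github.com/openai/math.

\bibitem[OAI2]{OAI2} \bysame, \emph{Rationality of the canonical unramified Arthur filtration}, preprint, 2026, github.com/openai/math.

\bibitem[OAI3]{OAI3} \bysame, \emph{The restricted geometric Langlands equivalence in positive characteristic}, preprint, 2026, github.com/openai/math.

\bibitem[VL]{VL} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Xu]{Xu} C.~Xue, \emph{Finiteness properties of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).

\end{thebibliography}

\end{document}
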